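# Spatially coupled sparse-graph codes reach the rate–distortion, Wyner–Ziv and Gelfand–Pinsker bounds with a linear-time encoder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random sparse-graph codes attain the limits of lossy compression and of coding with side information under exhaustive-search encoding. Simulations and the cavity method predict that, after spatial coupling, decimation guided by belief propagation does as well. We prove this for a local, soft form of decimation. On the coupled LDGM ensemble of any check degree $k\ge3$, the encoder reaches the condensation threshold, which approaches the Shannon bound exponentially fast in $k$. On coupled LDGM/LDPC compound codes it attains the binary rate–distortion, Wyner–Ziv and Gelfand–Pinsker bounds, with a check degree that is an absolute constant.

## 1. Introduction

Martinian and Wainwright [1, 2] showed that compound LDGM/LDPC codes of finite degree attain the binary Wyner–Ziv and Gelfand–Pinsker bounds under maximum-likelihood encoding and decoding. They chose sparse, locally tree-like graphs so that message passing could replace exhaustive search, and left open whether it can.

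**Previous results.** The decoding half is understood. Spatially coupled codes achieve capacity under belief propagation (BP) [3, 4], even at fixed degrees [5].

For the encoding half, rigorous results cover problems in which the constraints can be satisfied exactly: erasure quantization [6] and coupled XORSAT [7]. For Hamming distortion, Aref, Macris, Urbanke and Vuffray [8, 9] found by simulation that BP-guided decimation on coupled LDGM codes approaches the Shannon bound. Their cavity analysis predicts that it works down to the condensation threshold. Kumar, Vem, Narayanan and Pfister [10] gave similar evidence for the side-information problems. Without coupling, local algorithms are provably suboptimal for even $k\ge4$ and large check density [11].

To my knowledge, no polynomial-time encoder had been proved to approach the Hamming rate–distortion bound on a standard random LDGM or compound ensemble, coupled or not. The bounds are efficiently attainable with other codes, namely polar codes [12] and direct sums of short, exhaustively searched codes. The question here concerns the random locally tree-like codes themselves.

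**The obstacle.** Density evolution describes an ideal decimation, in which every decision is drawn from the exact posterior of a planted model. A real encoder makes small errors and feeds them back into later decisions. One must prove that these errors are not amplified.

**What is new.** Theorems 1 and 2 below answer the question positively. The proof has two parts.

1. A Kesten–Stigum-type stability condition implies that ideal soft decimation can be carried out by a local algorithm (§4).
2. Below condensation, the coupled chain satisfies this condition at every time. This follows from a conservation law and the translation symmetry of the decimation front (§§5–6).

Soft decimation is Eldan's stochastic localization, used algorithmically in [13]. Nam, Sly and Zhang [14] used it to realize the free Ising model on a regular tree as a factor of i.i.d., and the sharp threshold for that model is obtained in [15]. Section 4 follows the strong-solution strategy of [14], with different estimates that handle parity checks and inhomogeneous random trees.

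**Scope.** Each variable runs the decimation on its own bounded neighbourhood, using shared randomness. I do not analyse the single global run with hard decisions that is simulated in [9]. The constants in the running time are obtained by compactness and are not practical estimates.

## 2. Codes, encoder and results

Bits are written as $\pm1$. For a check $a$, let $\sigma_a$ be the product of the adjacent spins. Let $h$ be binary entropy in bits, and $D*p=D(1-p)+p(1-D)$.

### The ensemble

Fix a check degree $k\ge3$, integers $w,L$, and finitely many check classes $c$ with densities $\alpha_c>0$. Positions lie in $w^{-1}\mathbb Z$. There are $\lfloor\alpha_cn\rfloor$ checks of class $c$ at each position in $[0,L)$, and $n$ variables at each position in $[0,L+1-1/w)$. Let $\nu_w$ be uniform on $\{0,1/w,\dots,1-1/w\}$.

- In a **Poisson class**, each of the $k$ edges of a check at $z$ independently picks $\xi\sim\nu_w$ and a uniform variable at $z+\xi$.
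- There may be one **regular class**, of density $4/k$. Each check has $k$ sockets and each variable has four. Every socket picks an independent offset from $\nu_w$. Check sockets at $z$ with offset $\xi$ are matched uniformly to variable sockets at $z+\xi$ with offset $\xi$. Unmatched sockets are discarded.

A single Poisson class gives the coupled LDGM ensemble of [9]. A *compound code* has a Poisson class $G$, a regular class $H_1$ and a Poisson class $H_2$. The block length $N$ is the number of LDGM checks, or of $G$-checks. "With high probability" (w.h.p.) refers to $n\to\infty$ and includes the randomness of the code.

### The encoder

The input is a label $y_a=\pm1$ on every check. Choose reliabilities $\theta_c\in[0,1)$ and an integer ramp length $q$. A check $a$ of class $c$ at $z$ gets reliability
$$\theta_a=\lambda(z)\theta_c,\qquad \lambda(z)=\max\{0,\min\{1,\ z/q,\ (L-z)/q\}\}.$$
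A variable $j$ at position $x_j$ gets the rate $\rho_j=e^{-x_j}$ and an independent Brownian motion $W_j$.

On a finite factor tree $F$, let $m_j^F(Y)$ be the mean of $\sigma_j$ under the law proportional to
$$\prod_{a\in F}(1+\theta_ay_a\sigma_a)\prod_{j\in F}e^{Y_j\sigma_j}.$$
BP computes these means exactly. *Soft decimation* on $F$ is the process
$$dY_j=\rho_j\,m_j^F(Y)\,dt+\sqrt{\rho_j}\,dW_j,\qquad Y(0)=0.\tag{1}$$
Spins at position $x$ freeze at about time $e^x$, so a front sweeps along the chain.

Each variable $i$ runs an Euler scheme for (1) on its ball of radius $\ell$ until time $T$, and outputs $\hat\sigma_i=\operatorname{sign}Y_i(T)$. All balls use the same $W_j$. If its ball has a cycle or exceeds a fixed size, the variable outputs $+1$. No parameter depends on $n$, so the encoder uses $O(N)$ operations and a constant number of communication rounds.

### Results

The condensation distortion $D_{\rm cond}(k,R)$ is defined in §3.

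**Theorem 1 (threshold saturation for lossy compression).** Let $k\ge3$, $0<R<1$ and $\varepsilon>0$. Consider the coupled LDGM ensemble with $\alpha=1/R$, whose asymptotic rate is at most $R(1+1/L)$. For all sufficiently large $w$ and $L$, the encoder with suitable parameters compresses a uniform binary source with distortion at most $D_{\rm cond}(k,R)+\varepsilon$ w.h.p. Moreover, for $k\ge10^4$,
$$1-h\big(D_{\rm cond}(k,R)\big)\ge R\,(1-3e^{-k/8}).$$

**Theorem 2 (the exact bounds at fixed degree).** Fix $k\ge10^4$. For every $\varepsilon>0$, coupled compound codes with check degree $k$ and at most $4k$ edges per symbol achieve the following w.h.p. in time $O(N)$, using the encoder above and a BP decoder.

(a) *Wyner–Ziv.* Let $0<D<\frac12$ and $0<p\le\frac12$. The decoder sees the uniform source through a BSC($p$). The rate is at most $h(D*p)-h(D)+\varepsilon$ and the distortion is at most $D+\varepsilon$.

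(b) *Gelfand–Pinsker.* Let $0\le p<D<\frac12$. The channel adds a uniform host sequence known to the encoder, and Bernoulli($p$) noise. The input has relative weight at most $D+\varepsilon$, the rate is at least $h(D)-h(p)-\varepsilon$, and the whole message is recovered.

Taking $p=\frac12$ in (a) gives the rate–distortion function. Time sharing gives the full Wyner–Ziv and Gelfand–Pinsker envelopes. Part (b) also uses standard linear-time codes, with arbitrarily small overhead, to send a short header and remove residual errors. The constant $10^4$ is not optimized.

## 3. The planted tree and density evolution

### The tree

As $n\to\infty$, the neighbourhood of a uniform variable converges to the following branching tree $\mathcal T$, with root $o$.

A variable at $x$ has $d_c$ child checks of class $c$, at independent positions $x-\xi$. Here $d_c\sim\text{Poisson}(k\alpha_c)$ for a Poisson class. For the regular class $d_c=4$, or $3$ if the parent check is regular. A check at $z$ has $k-1$ child variables at independent positions $z+\xi$.

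Checks outside $[0,L)$ are deleted. Since $\lambda=0$ there, keeping them would change no posterior, and we keep them when convenient.

Distances count variable-to-variable steps, and $|j|$ is the depth of $j$. We write $j\ge i$ if $j=i$ or $j$ descends from $i$. The mean number of child variables is at most $\Delta=\max(2,k^2\sum_c\alpha_c)$.

In the **planted model**, the spins $\sigma_j$ are independent and uniform, and $y_a=\sigma_a$ with probability $(1+\theta_a)/2$, independently. Given $\mathcal T$, the labels $y_a$ are independent and uniform: exploring outwards, every check contains a fresh spin. Thus planted labels have exactly the law of the encoder's input.

### Channels

We identify a binary-input symmetric channel with the law of $\mu=|\mathbb E[\sigma\mid\text{output}]|$. These laws form a compact space in the weak topology. The channel with $\mu=0$ is *zero*, and the one with $\mu=1$ is *perfect*.

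Write $\circledast$ for combining independent observations of one bit, and $\boxtimes$ for the induced observation of the product of two bits. Put
$$M_l=\mathbb E\mu^{2l},\qquad M=M_1,\qquad Z=\mathbb E\sqrt{1-\mu^2},\qquad \kappa_l=\frac1{2l(2l-1)}.$$
Let $I$ be mutual information in nats, and $\langle\mathsf a,\mathsf b\rangle=I(\mathsf a\boxtimes\mathsf b)$. We use these standard facts [4, §II; 16, Ch. 4].

- $I=\sum_l\kappa_lM_l$, so $M/2\le I\le M\ln2$. Each $M_l$ is multiplicative under $\boxtimes$.
- $I(\mathsf a\circledast\mathsf b)=I(\mathsf a)+I(\mathsf b)-\langle\mathsf a,\mathsf b\rangle$.
- $Z$ is multiplicative under $\circledast$. Also $1-M\le Z\le\sqrt{1-M}$ and $\ln2-I\le Z$.
- Both operations are continuous and preserve the degradation order. Each $M_l$ increases with information, and ordered channels with equal $M$ are equal.

Let $\mathsf B_\theta$ be the channel with $\mu=\theta$, and put $C(\theta)=I(\mathsf B_\theta)$. Let $\mathsf N_\gamma$ be the Gaussian channel with signal-to-noise ratio $\gamma$.

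### Density evolution

Given functions $\lambda(z)\in[0,1]$ and $\gamma(x)\ge0$, a *solution* is a family of channels satisfying
$$\begin{aligned}
\bar{\mathsf a}_c(z)&=\int\mathsf a_c(z+\xi)\,\nu_w(d\xi),&
\mathsf b_c(z)&=\mathsf B_{\lambda(z)\theta_c}\boxtimes\bar{\mathsf a}_c(z)^{\boxtimes(k-1)},\\
\bar{\mathsf b}_c(x)&=\int\mathsf b_c(x-\xi)\,\nu_w(d\xi),&
\mathsf g(x)&=\mathsf N_{\gamma(x)}\circledast\mathop{\circledast}_c\mathbb E\,\bar{\mathsf b}_c(x)^{\circledast d_c}.
\end{aligned}\tag{2}$$
Here $d_c$ has its root distribution. For Poisson classes $\mathsf a_c=\mathsf g$. For the regular class, $\mathsf a_c$ is given by the formula for $\mathsf g$ with $3$ in place of $4$.

Positions range over a translate of $w^{-1}\mathbb Z$. We also allow $w=\infty$, with real positions and $\nu_\infty$ uniform on $[0,1]$. In (2) we allow $\theta_c=1$.

Iterating from zero gives the least informative solution, called *free*. By martingale convergence, it describes the posterior of a spin given all observations in its subtree. It increases with $\lambda$ and $\gamma$. In particular, it is nonincreasing in $x$ when both functions are nonincreasing.

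A *fixed point* is a constant solution with $\gamma=0$ and constant $\lambda$. Its potential is
$$\Phi=I(\mathsf g)-\sum_c\alpha_c\sum_l\kappa_l(\lambda\theta_c)^{2l}\varphi(M_l(\mathsf a_c)),\qquad
\varphi(t)=kt^{k-1}-(k-1)t^k.\tag{3}$$
The zero fixed point has $\Phi=0$. Subadditivity of $I$ shows that every fixed point satisfies
$$M(\mathsf g)\le2k\Big(\sum_c\alpha_c\theta_c^2\Big)M(\mathsf g)^{k-1}.\tag{4}$$
So nonzero fixed points have $M(\mathsf g)$ bounded away from zero.

The *no-condensation condition* is:

> **(NC)** For every $\lambda\in[0,1]$, every nonzero fixed point has $\Phi>0$.

This is the cavity-method criterion, in which $\Phi$ is called the complexity. For one Poisson class with $\alpha=1/R$, let $\theta_*$ be the supremum of the $\theta\in[0,1]$ satisfying (NC). Define $D_{\rm cond}(k,R)=(1-\theta_*)/2$.

Our main technical result says that the encoder reproduces the test channel locally.

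**Theorem 3.** Suppose $\bar\theta=\max_c\theta_c<1$ and (NC) holds. There is $q$ such that the following holds for all $w\ge q$, all $L,r$, and all $\delta>0$. For suitable encoder parameters, the encoder on $\mathcal T$ with uniform labels can be coupled with the planted model, with the same tree and labels, so that
$$\mathbb P(\hat\sigma_j=\sigma_j\text{ for all }|j|\le r)\ge1-\delta.$$

Sections 4–6 prove this theorem.

## 4. Stability implies locality

Assume $\bar\theta<1$. Add to the planted model the observations
$$Y_j(t)=\rho_jt\,\sigma_j+\sqrt{\rho_j}\,B_j(t),$$
where the $B_j$ are independent Brownian motions. The value $Y_j(t)$ is a sufficient statistic for the path up to time $t$. Put
$$m_j(t)=\mathbb E[\sigma_j\mid\mathcal T,y,Y(t)],\qquad
W_j(t)=\rho_j^{-1/2}\Big(Y_j(t)-\rho_j\int_0^tm_j(s)\,ds\Big).$$
The *innovations* $W_j$ are martingales in the observation filtration, with brackets $\delta_{ij}t$. By Lévy's characterization, they are independent Brownian motions given $(\mathcal T,y)$. They will be the encoder's randomness.

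On a finite tree, the innovations determine $Y$ through the Lipschitz equation (1). We need this to remain true on the infinite tree.

### Effective couplings

A *schedule* in $[t_0,t_1]$ is a sequence $s_0,s_1,\dots$ in that interval. Its posterior conditions on $\mathcal T$, $y$ and all $Y_j(s_{|j|})$. This is a Markov field on the tree, being the limit of the posteriors on finite balls.

For $j>i$, write the posterior of $(\sigma_i,\sigma_j)$ as proportional to $\exp(J\sigma_i\sigma_j+f\sigma_i+f'\sigma_j)$. Define $\tau(i,j)=\tanh|J|$ and $\tau(i,i)=1$. Let $K(i,j)$ be the slope of the affine function $\mathbb E[\sigma_j\mid\sigma_i]$ under the posterior.

**(T1)** We have $|K(i,j)|\le\tau(i,j)$, and $\tau(i,j)\le\tau(i,v)\tau(v,j)$ for $i\le v\le j$.

Indeed, $K=\frac12[\tanh(f'+J)-\tanh(f'-J)]$, so $\tau$ is the maximum of $|K|$ over additional fields at $j$. Such a field changes none of the three couplings, and $K$ is multiplicative along paths.

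**(T2)** If $j$ is a child of $i$ through the check $a$, then $\tau(i,j)$ is $\theta_a$ times the product of the absolute BP magnetizations sent to $a$ by its other $k-2$ children. In particular $\tau(i,j)\le\bar\theta$.

**(T3)** The coupling $\tau(i,j)$ depends only on the interior of the path from $i$ to $j$ and the subtrees attached to that interior. It is unchanged by the substitution $y_a\mapsto y_a\sigma_a$, $Y_j\mapsto\sigma_jY_j$, after which the observations are independent given the tree. So it is independent of the subtree at $j$, given the *type* of $j$ (its position and parent class).

Define
$$\chi_r(x)=\sup_{\text{schedules}}\ \mathbb E_x\sum_{|j|=r}\tau(o,j)^2,$$
where the root is at $x$. By (T3), this also bounds the corresponding sum below a non-root variable at $x$. Hence
$$\chi_{r+r'}(x)\le\chi_r(x)\sup_{x'}\chi_{r'}(x').\tag{5}$$
Call $[t_0,t_1]$ **stable** if every position $x$ in the chain has some $r\ge1$ with $\chi_r(x)\le\frac12$.

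**Proposition 4.** If $[0,T]$ is a finite union of stable intervals, then every $Y_i(T)$ is almost surely a function of $(\mathcal T,y,W)$.

Fix a stable interval. There are finitely many positions, so (5) implies that $\sup_x\chi_r(x)$ decays exponentially. Choose $b>1$ with
$$b\bar\theta^2\le1,\qquad \chi:=\sum_{r\ge0}b^r\sup_x\chi_r(x)<\infty.$$
Put $\omega(i,j)=b^{|j|-|i|}\tau(i,j)^2\le1$ and $V_i=\sum_{j\ge i}\omega(i,j)$. The constants in the next two lemmas are uniform over schedules.

**Lemma 5.** There is $C_1$ such that $\Xi:=\sup_i(V_i/C_1-|i|)$ satisfies $\mathbb Ee^{\Xi}\le4$.

*Proof.* We use a tree-graph expansion in the style of Aizenman and Newman [17]. For $\epsilon>0$, let
$$X_r(i)=\prod_{j\ge i,\ |j|-|i|<r}(1+\epsilon\,\omega(i,j))-1.$$
Let $f_r$ be the supremum of its expectation over types and schedules, so $f_0=0$.

Expand $X_{r+1}(i)$ as a sum over nonempty sets $U$ of variables. Group the sets by their last common ancestor variable $v$. Either $v\in U$, or $U$ meets the subtrees of at least two child variables of $v$. If $v_j$ denotes the child of $v$ above $j$, then (T1) and $\omega\le1$ give
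$$\prod_{j\in U}\omega(i,j)\le\omega(i,v)\prod_{j\in U\setminus\{v\}}\omega(v_j,j).$$

Let $d=(k-1)\sum_cd_c$, with the root distributions. It stochastically dominates the number of children of any variable. If $f_r\le1$, then (T3) gives
$$f_{r+1}\le\chi\,\mathbb E\big[\epsilon(1+f_r)^d+(1+f_r)^d-1-df_r\big]\le\chi'(\epsilon+f_r^2),$$
where $\chi'=\chi\,\mathbb E2^d\in[1,\infty)$. Taking $\epsilon=1/(4\chi'^2)$, induction yields $f_r\le1/(2\chi')$ for all $r$.

Set $c_0=\ln(1+\epsilon)$. By convexity $e^{c_0\omega}\le1+\epsilon\omega$, so $\mathbb Ee^{c_0V_i}\le2$ for every type. With $C_1=\ln(2\Delta)/c_0$,
$$\mathbb E(2\Delta)^{\Xi}\le\sum_{r\ge0}\Delta^r\cdot2\cdot(2\Delta)^{-r}=4.$$
Since $\Xi>0$ and $2\Delta>e$, the lemma follows. ∎

Put $\beta_0=\frac14\ln b$ and
$$\|v\|_\beta^2=\sum_j(\Xi+|j|)\,e^{2\beta|j|}v_j^2.$$

**Lemma 6.** There is a constant $C_2$ such that the posterior covariance matrix $\Sigma$ satisfies
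$$|u^{\mathsf T}\Sigma v|\le C_2\|u\|_{-\beta}\|v\|_\beta$$
for all finitely supported $u,v$ and all $|\beta|\le\beta_0$.

*Proof.* Work under the posterior. Let $\zeta_o=\sigma_o-\mathbb E\sigma_o$, and otherwise $\zeta_i=\sigma_i-\mathbb E[\sigma_i\mid\sigma_{\text{parent}(i)}]$. Then
$$\sum_jv_j(\sigma_j-\mathbb E\sigma_j)=\sum_i\tilde v_i\zeta_i,\qquad \tilde v_i=\sum_{j\ge i}K(i,j)v_j.$$
The $\zeta_i$ have variance at most one. By the Markov property, two of them are orthogonal unless they belong to children of the same check. Therefore
$$|u^{\mathsf T}\Sigma v|\le k\Big(\sum_ie^{-2\beta|i|}\tilde u_i^2\Big)^{1/2}\Big(\sum_ie^{2\beta|i|}\tilde v_i^2\Big)^{1/2}.$$
By Cauchy–Schwarz, (T1) and $|\beta|\le\beta_0$,
$$e^{2\beta|i|}\tilde v_i^2\le V_i\sum_{j\ge i}b^{-(|j|-|i|)/2}e^{2\beta|j|}v_j^2.$$
Use $V_i\le C_1(\Xi+|j|)$ and sum the geometric series over the ancestors $i$ of each $j$. The same argument applies to $u$ with $-\beta$. ∎

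### Proof of Proposition 4

Subdivide each stable interval into pieces $[t_0,t_1]$ with
$$C_2(t_1-t_0)\le\min(\beta_0/2,\ 1/4).$$
Let $\mathcal G=\sigma(\mathcal T,y,Y(t_0))$. By induction over the pieces, it suffices to show that $Y_i(t_1)$ is determined by $\mathcal G$ and $W$.

*Finite approximation.* Let $\Lambda\ni i$ be a ball about the root. After time $t_0$, observe only the $Y_j$ with $j\in\Lambda$. Let $m^\Lambda$ and $W^\Lambda$ be the resulting posterior means and innovations on $[t_0,t_1]$.

Given $\mathcal G$, the process $W^\Lambda$ is a standard Brownian motion, and $Y_\Lambda$ solves a finite-dimensional equation of the form (1). Its drift is smooth, with bounded Jacobian $\rho\Sigma_t$. Here $\rho=\operatorname{diag}(\rho_j)$, and $\Sigma_t$ is the covariance on $\Lambda$ for the schedule equal to $t$ on $\Lambda$ and $t_0$ elsewhere. Let $\Xi_t$ belong to the same schedule.

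Thus $Y_i(t_1)=\Psi^\Lambda(W^\Lambda)$ for a $\mathcal G$-measurable Lipschitz functional $\Psi^\Lambda$. Its derivative with respect to $dW_j^\Lambda(t)$ is $\sqrt{\rho_j}\,v_j(t)$, where
$$v'=-\Sigma_t\rho v,\qquad v(t_1)=e_i.$$

*A derivative bound uniform in $\Lambda$.* Put
$$\beta(t)=\beta_0-C_2(t_1-t)\ge\beta_0/2,\qquad Q(t)^2=\sum_je^{2\beta(t)|j|}v_j(t)^2.$$
Since $\rho_j\le1$, Lemma 6 gives
$$-\tfrac12(Q^2)'\le-C_2\sum_j|j|e^{2\beta(t)|j|}v_j^2+C_2\|v\|_{\beta(t)}^2=C_2\,\Xi_t\,Q^2.$$
Hence $\sup_tQ(t)\le e^{\beta_0|i|}\exp(C_2\int_{t_0}^{t_1}\Xi_t\,dt)$. By Jensen's inequality and Lemma 5,
$$\mathbb E\sup_tQ(t)^4\le4e^{4\beta_0|i|}.$$
Lemma 6 with $\beta=\beta_0/4$ also bounds the Euclidean norm of $v'$ by a constant times $(1+\Xi_t)Q(t)$. Consequently
$$\mathbb E\int_{t_0}^{t_1}\sum_j\big[(1+|j|)v_j^2+(v_j')^2\big]\,dt\le C_3,\tag{6}$$
with $C_3$ independent of $\Lambda$.

*Passing to the limit.* We use the compactness idea of Da Prato, Malliavin and Nualart [18]. Let $(\phi_l)_{l\ge0}$ be the orthonormal cosine basis on $[t_0,t_1]$. Put $g_{jl}^\Lambda=\int\phi_l\,dW_j^\Lambda$ and $g_{jl}=\int\phi_l\,dW_j$. Parseval's identity and integration by parts turn (6) into
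$$\mathbb E\sum_{j,l}(1+|j|+l^2)\Big(\frac{\partial\Psi^\Lambda}{\partial g_{jl}^\Lambda}\Big)^2\le C_4.\tag{7}$$

Given $\mathcal G$, expand $\Psi^\Lambda$ in orthonormal Hermite polynomials of $g^\Lambda$. Give the multi-index $(n_{jl})$ the weight $\sum_{j,l}(1+|j|+l^2)n_{jl}$. Let $P_E^\Lambda$ be the part of weight at most $E$. By (7),
$$\mathbb E\,|Y_i(t_1)-P_E^\Lambda(g^\Lambda)|^2\le C_4/E.$$

Almost surely only finitely many multi-indices have weight at most $E$. The squared coefficients sum to at most $\mathbb E[Y_i(t_1)^2\mid\mathcal G]$, whatever $\Lambda$ is. As $\Lambda$ exhausts the tree, martingale convergence gives $m_j^\Lambda(t)\to m_j(t)$, and so $g_{jl}^\Lambda\to g_{jl}$ in probability. It follows that
$$P_E^\Lambda(g^\Lambda)-P_E^\Lambda(g)\to0\quad\text{in probability}.$$
Letting $E\to\infty$ exhibits $Y_i(t_1)$ as a limit in probability of functions of $(\mathcal G,W)$. ∎

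**Corollary 7.** If every $[0,T]$ is a finite union of stable intervals, then the conclusion of Theorem 3 holds.

*Proof.* Drive the encoder with the innovations $W$. Condition on the tree and fix $i$. By Proposition 4, $Y_i(T)$ can be approximated in probability by a continuous function $f(y,W)$ of finitely many labels and Brownian values.

Let $F$ be the ball of radius $\ell$ about $i$. Let $W^F$ be the innovations computed from the observations in $F$ alone, and let $\Psi_F$ be the solution map of (1) at $(i,T)$. Then $\Psi_F(y,W^F)=Y_i(T)$ exactly. On $F$, the pairs $(y,W^F)$ and $(y,W)$ have the same law. So, for large $\ell$,
$$\Psi_F(y,W)-f(y,W)\ \overset{d}{=}\ Y_i(T)-f(y,W^F).$$
Martingale convergence gives $f(y,W^F)\to f(y,W)$. Hence $\Psi_F(y,W)\to Y_i(T)$ in probability as $\ell\to\infty$.

Finally, $\operatorname{sign}Y_i(T)\to\sigma_i$ as $T\to\infty$, and the Euler scheme converges on each finite ball. Choose $T$, then $\ell$, then the step size and the size cap. ∎

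## 5. Compactness and a conservation law

**Lemma 8.** Take solutions of (2) along a sequence with $w\to\infty$. Suppose $\lambda$ and $\gamma$ converge locally uniformly to continuous limits. Then a subsequence converges locally uniformly to a solution with $w=\infty$.

*Proof.* At adjacent lattice sites, the channels $\bar{\mathsf b}_c$ differ by at most $1/w$ in total variation. Arzelà–Ascoli gives a subsequence along which they converge locally uniformly. By continuity of the operations, so do $\mathsf g$ and $\mathsf a_c$. The averages in (2) are Riemann sums, so all the equations pass to the limit. ∎

The next identity is a continuum form of the shift argument used to prove threshold saturation [4].

**Lemma 9.** Let $w=\infty$, let $\lambda$ be constant, and let $\gamma$ be $C^1$. For any solution, define
$$\Phi(x)=I(\mathsf g(x))+\sum_c\alpha_c\Big[-kI(\bar{\mathsf b}_c(x))-\langle\bar{\mathsf a}_c(x),\mathsf b_c(x)\rangle+k\int_{x-1}^x\langle\mathsf a_c(z+1),\mathsf b_c(z)\rangle\,dz\Big].$$
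Then
$$\Phi'(x)=\tfrac12\gamma'(x)\,\big(1-M(\mathsf g(x))\big).\tag{8}$$
For a fixed point, $\Phi(x)$ equals (3).

*Proof.* The window averages are Lipschitz in total variation, so all the channels are continuous in $x$. Extend $I$ and $\langle\cdot,\cdot\rangle$ linearly to signed measures. Then
$$\bar{\mathsf b}_c'(x)=\mathsf b_c(x)-\mathsf b_c(x-1),\qquad \bar{\mathsf a}_c'(x)=\mathsf a_c(x+1)-\mathsf a_c(x).$$
The I-MMSE identity [19] states that $\partial_\gamma I(\mathsf N_\gamma\circledast\mathsf c)=\frac12(1-M(\mathsf N_\gamma\circledast\mathsf c))$ for any channel $\mathsf c$. Together with the product rule and $\mathbb Ed_c=k\alpha_c$, it gives
$$I(\mathsf g)'=\tfrac12\gamma'(1-M(\mathsf g))+\sum_ck\alpha_c\big[I(\bar{\mathsf b}_c')-\langle\mathsf a_c,\bar{\mathsf b}_c'\rangle\big].$$
Since $\langle\bar{\mathsf a}_c,\mathsf b_c\rangle=I(\mathsf B_{\lambda\theta_c}\boxtimes\bar{\mathsf a}_c^{\boxtimes k})$, its derivative is $k\langle\mathsf a_c(x+1)-\mathsf a_c(x),\mathsf b_c(x)\rangle$. The derivative of the integral is
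$$\langle\mathsf a_c(x+1),\mathsf b_c(x)\rangle-\langle\mathsf a_c(x),\mathsf b_c(x-1)\rangle.$$
On adding, all terms cancel except (8). The last assertion follows from the moment expansion of $I$. ∎

If $\gamma\to\infty$ as $x\to-\infty$, the variable channels become perfect. In that case
$$\Phi(-\infty)=\ln2-\sum_c\alpha_cC(\lambda\theta_c).\tag{9}$$

## 6. The coupled chain is stable

Assume (NC) and $\bar\theta<1$. At time $t$ the field strength is $\gamma(x)=te^{-x}$, which is the profile $e^{-x}$ translated by $\ln t$. We first show that information does not run ahead of this front.

**Lemma 10.** For every $\eta>0$ there is $K$ with the following property. Suppose $w\ge K$, $\gamma(x)=e^{-x}$, and $\lambda$ is $(1/K)$-Lipschitz and vanishes for large $z$. Then the free solution has $M(\mathsf g(x))\le\eta$ for $x\ge K$.

*Proof.* By (4), we may assume that every nonzero fixed point has $M(\mathsf g)>\eta$. Replacing $\lambda(z)$ by $\sup_{z'\ge z}\lambda(z')$ only adds information. The free solution is then nonincreasing and tends to zero at $+\infty$.

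Suppose the claim fails along a sequence $K\to\infty$. Recentre each solution at the last site where $M(\mathsf g)>\eta$. These sites tend to $+\infty$. Lemma 8 gives a monotone continuum solution with $\gamma=0$, constant $\lambda$, and $M(\mathsf g(0))=\eta$.

Its limits at $\pm\infty$ are fixed points. The right limit is zero and the left limit is nonzero. By (8) they have the same potential, namely zero. This contradicts (NC). ∎

### Far from the front

Take schedules in $[1,2]$. Since $k\ge3$, (T2) and (5) give
$$\chi_2(x)\le\Delta^2\sup_{x'\ge x-1}M(\mathsf g(x')),\tag{10}$$
where $\mathsf g$ is the free solution at the end of the time interval. By Lemma 10, this is small for large $x$.

For very negative $x$, consider a two-step path. Let its couplings be $J_1,J_2$, and let $f$ be the total external field at its middle variable $v$. The effective coupling $J$ satisfies
$$e^{4J}=\frac{\cosh2f+\cosh2(J_1+J_2)}{\cosh2f+\cosh2(J_1-J_2)}.$$
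Here $|J_1|,|J_2|\le\bar J:=\operatorname{artanh}\bar\theta$, and $|f|\ge|Y_v|-\bar J\deg v$. As $x\to-\infty$, this lower bound tends to infinity in probability, uniformly in $w$, $\lambda$ and the schedule. Dominated convergence gives $\chi_2(x)\to0$ uniformly.

Hence there is $K_0$ such that, for all large $w$ and $q$ and every translate of the chain,
$$\chi_2(x)\le\tfrac12\qquad\text{whenever }|x|>K_0.\tag{11}$$

### The travelling front

**Lemma 11.** Let $w=\infty$, let $\lambda$ be constant, and let $\gamma(x)=e^{-x}$. Suppose a solution tends to zero at $+\infty$. Then:

(a) it is the free solution;

(b) on the corresponding tree at time $1$, $\chi_{2r}(x)\to0$ as $r\to\infty$, for every $x$.

*Proof.* (a) The free solution is less informative, so it also tends to zero. By (8) and (9), the two solutions have the same finite value of
$$\int_{\mathbb R}e^{-x}\big(1-M(\mathsf g(x))\big)\,dx.$$
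They are ordered and continuous, so $\mathsf g=\mathsf g^{\rm free}$.

For the regular class, $\mathsf g=\mathsf a_c\circledast\bar{\mathsf b}_c$. Monotonicity then forces $I(\mathsf a_c\circledast\bar{\mathsf b}_c^{\rm free})=I(\mathsf a_c^{\rm free}\circledast\bar{\mathsf b}_c^{\rm free})$. Equivalently,
$$\sum_l\kappa_l\big[M_l(\mathsf a_c)-M_l(\mathsf a_c^{\rm free})\big]\big[1-M_l(\bar{\mathsf b}_c^{\rm free})\big]=0.$$
The first bracket is nonnegative and the second is at least $1-\bar\theta^2>0$. So $\mathsf a_c=\mathsf a_c^{\rm free}$.

(b) On a finite ball, the filtering equation reads $dm_o=\sum_j\sqrt{\rho_j}\,\Sigma_t(o,j)\,dW_j$. Since $|m_o|\le1$, Itô's isometry and Fatou's lemma give, on the infinite tree,
$$\int_0^\infty\mathbb E_0\sum_j\rho_j\Sigma_t(o,j)^2\,dt\le1.$$
The model with root at $0$ and time $e^{-x}$ is a translate of the model with root at $x$ and time $1$. This converts the bound on a time integral into a bound at one fixed time:
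$$\int_{\mathbb R}\mathbb E_x\sum_je^{-x_j}\Sigma_1(o,j)^2\,dx\le1.\tag{12}$$

The argument for (11) applies here too, because $\mathsf g$ tends to zero. Choose $U=[-K,K]$ containing the given $x$, with $\chi_2\le\frac12$ outside $U$. Let $\chi_r(x',U)$ denote $\chi_r(x')$ with the sum restricted to $x_j\in U$.

We compare $\tau$ with the covariance. Given all other spins, each value of $\sigma_j$ has posterior probability at least
$$\pi_j=\tfrac12\exp(-2|Y_j|-2\bar J\deg j).$$
If $p_{\pm\pm}$ are the four posterior probabilities of $(\sigma_o,\sigma_j)$, then
$$|\Sigma_1(o,j)|=4\tau(o,j)\big(\sqrt{p_{++}p_{--}}+\sqrt{p_{+-}p_{-+}}\big)^2\ge16\,\tau(o,j)\,\pi_o^2\pi_j^2.$$

By (T3), given the type of $j$, the variable $\pi_j$ is independent of $(\tau(o,j),\pi_o)$. Its fourth moment is bounded below for $x_j\in U$. The variable $\pi_o$ depends only on $|Y_o|$ and the root degrees $d_c$. Given these, each branch at the root has a law depending only on its class and the root position. Also $\mathbb E[\pi_o^4d_c]/\mathbb Ed_c$ is bounded below for root positions $|x'|\le K+1$. So, for some $c_1>0$, all such $x'$ and all $r\ge1$,
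$$\mathbb E_{x'}\sum_{|j|=r,\ x_j\in U}\Sigma_1(o,j)^2\ge c_1\,\chi_r(x',U).$$
By (12), $\sum_r\int_{-K-1}^{K+1}\chi_r(x',U)\,dx'<\infty$.

A child's position has density at most one. Hence
$$\chi_r(x,U)\le\Delta\int_{x-1}^{x+1}\chi_{r-1}(x',U)\,dx'\longrightarrow0.$$
Finally, split each path at its last even-numbered step in $U$. By (T1) and (T3),
$$\chi_{2r}(x)\le\chi_{2r}(x,U)+\Delta^2\sum_{s<r}2^{-(r-s-1)}\chi_{2s}(x,U)\longrightarrow0.\qquad∎$$

### Proof of Theorem 3

We claim that, for all large $q$, all $w\ge q$ and all $L$, every interval with $0<t_0\le t_1\le(1+1/q)t_0$ is stable.

Otherwise there is a sequence with $q\to\infty$, and positions $x_q$ such that $\chi_r(x_q)>\frac12$ for all $r\ge1$. Translate so that $t_0=1$. By (11), the $x_q$ are bounded. Along a subsequence, $x_q\to x$ and $\lambda$ converges locally uniformly to a constant.

By Lemmas 8 and 10, along a further subsequence the free solutions at times $1$ and $t_1$ converge to continuum solutions that vanish at $+\infty$. By Lemma 11(a), both limits are the free continuum solution. The message channels of any schedule lie between those at times $1$ and $t_1$. So they converge to the same limit, uniformly over schedules.

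For fixed $r$, the sum $\sum_{|j|=r}\tau(o,j)^2$ is a continuous function of the reliabilities and fields in the first $r$ generations, and of the messages sent up by generation $r$. It is bounded by the size of that generation. Couple the trees to have the same shape, with offsets $\lfloor w\xi\rfloor/w$ for $\xi$ uniform on $[0,1]$.

Dominated convergence now shows that $\chi_r(x_q)$ tends to the continuum value $\chi_r(x)$. Thus $\chi_r(x)\ge\frac12$ for every $r$, contradicting Lemma 11(b). This proves the claim.

For small $t_1$, the whole chain lies far ahead of the front. So $[0,t_1]$ is stable, by (10) and Lemma 10. Every $[0,T]$ is therefore a finite union of stable intervals, and Corollary 7 applies. ∎

## 7. The potential at fixed degree, and the decoder

Put
$$S=\ln2-\sum_c\alpha_cC(\theta_c),\qquad A=\sum_{c\text{ Poisson}}\alpha_c\theta_c^2.$$
In this section assume $k\ge10^4$ and $\frac12\le A\le2$. The regular class, if present, has reliability one. Write $M=M(\mathsf g)$ and $M'=M(\mathsf a_{\rm reg})$.

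**Lemma 12.** Consider a nonzero fixed point with $\lambda\in[0,1]$.

(a) Without a regular class, $\Phi\ge S-e^{-k/8}$.

(b) With a regular class, $\Phi\ge S$, and the inequality is strict if $M'<1$.

*Proof.* The number $1-\varphi(t)$ is the probability of at least two failures in $k$ trials with success probability $t$. So $1-\varphi(t)\ge(1-t)^2$. Subtract $S$ from (3) and discard the nonnegative terms with $l\ge2$:
$$\Phi-S\ge-Z(\mathsf g)+\frac A2\big(1-\lambda^2\varphi(M)\big)+\frac2k\big(1-\lambda^2\varphi(M')\big).\tag{13}$$
The last term is omitted in case (a). By (4), $M^{k-2}\ge1/(6k)$. Hence
$$Z(\mathsf g)\le\sqrt{1-M}\le\sqrt{\ln(6k)/(k-2)}<1/27.$$

Put $u=\lambda^2M^{k-1}$. If $u\le\frac12$, then
$$\lambda^2\varphi(M)=u\big(1+(k-1)(1-M)\big)\le u(1-\ln u)\le\tfrac12(1+\ln2).$$
The middle term of (13) is then at least $(1-\ln2)/8>1/27$, so $\Phi>S$.

Now let $u>\frac12$. Since $1-Z\ge M/2$ for every channel, the Poisson classes contribute to $Z(\mathsf g)$ the factor
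$$\exp\Big(-k\sum_{c\text{ Poisson}}\alpha_c(1-Z(\mathsf b_c))\Big)\le e^{-kAu/2}\le e^{-k/8}.$$
This proves (a). The regular class contributes the factor
$$Z(\mathsf b_{\rm reg})^4\le(1-\lambda^2M'^{\,k-1})^2\le k^2\big[1-\lambda^2+\lambda^2(1-M')^2\big]\le k^2\big(1-\lambda^2\varphi(M')\big).$$
Since $k^2e^{-k/8}\le1/k$, (13) gives $\Phi-S\ge(1-\lambda^2\varphi(M'))/k$. This proves (b). ∎

The same tools give the decoding statement we need, which is threshold saturation of the familiar kind [3, 4].

**Lemma 13.** Suppose the regular class is present and $S<0$. Let $\lambda=1$ and $\gamma(x)=\min(x,0)^2$. For every $\delta>0$ and all large $w$, the free solution has $M'(x)\ge1-\delta$ at every position.

*Proof.* At a fixed point,
$$1-M'\le Z(\mathsf b_{\rm reg})^3\le\big(k(1-M')\big)^{3/2}.$$
So either $M'=1$ or $1-M'\ge k^{-3}$. We may assume $\delta<k^{-3}$.

Suppose the claim fails along a sequence $w\to\infty$. Recentre at the first site where $M'<1-\delta$. These sites are bounded below, because $\gamma\to\infty$ at $-\infty$. Lemma 8 gives a monotone continuum solution with $M'(0)=1-\delta$, whose field is either zero or a translate of $\gamma$.

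In both cases its left limit is perfect, so $\Phi(-\infty)=S$. Its right limit is an imperfect fixed point. Its potential exceeds $S$, by Lemma 12 if it is nonzero and by $S<0$ if it is zero. But (8) says that $\Phi$ is nonincreasing, a contradiction. ∎

**Consequence for the finite chain.** Suppose the decoder knows the spins outside $[q+1,L-q-1]$, and observes the checks in $[q,L-q]$ with reliabilities $\theta_c$. All other checks touch only known spins. So the decoder has at least the information in a translate of the model of Lemma 13.

A spin's posterior error probability is at most $(1-M)/2\le\delta/2$. By martingale convergence, a finite number of BP iterations gives bit error probability at most $\delta$ in the planted model. The required $w$ does not depend on $q$ or $L$.

## 8. Proofs of the coding theorems

The neighbourhoods of two independent uniform variables converge to independent copies of $\mathcal T$. By Chebyshev's inequality, empirical averages of bounded local functions therefore converge in probability to their tree expectations. This covers averages over checks too, since degrees have bounded second moments.

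The encoder and the finite-iteration BP decoder are local. So, by Theorem 3, we may compute their distortion and bit error rates with the planted $\sigma$ in place of $\hat\sigma$, up to an arbitrarily small error.

### Proof of Theorem 1

By (4), $\theta_*>0$. Choose $\theta<\theta_*$ close to $\theta_*$. Use the source as the labels $y$, send $\hat\sigma$, and reconstruct $(\hat\sigma_a)_a$.

In the planted model, a check at $z$ disagrees with its label with probability $(1-\lambda(z)\theta)/2$. The average is $(1-\theta)/2+O(q/L)$. This proves the first assertion.

For the second, choose $\theta<1$ with $C(\theta)/R=\ln2-2e^{-k/8}$. Then $A\in[\frac12,2]$ and $S=2e^{-k/8}$, so Lemma 12(a) gives (NC). Therefore
$$1-h(D_{\rm cond})\ge C(\theta)/\ln2\ge R(1-3e^{-k/8}).\qquad∎$$

### Proof of Theorem 2

Let $G,H_1,H_2$ have densities $\alpha,\ 4/k,\ \alpha_2$. Put $\theta=1-2D$ and $S_0=(1-4/k)\ln2$, and let $\eta>0$ be small. We use the following reliabilities for $(G,H_1,H_2)$.

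| Problem | Encoding triple | Decoding triple |
|---|---|---|
| Wyner–Ziv | $(\theta,1,0)$ | $((1-\eta)\theta(1-2p),\,1,\,1)$ |
| Gelfand–Pinsker | $(\theta,1,1)$ | $(1-2p,\,1,\,0)$ |

Choose $\alpha,\alpha_2$ so that $\alpha C(\theta_G)+\alpha_2C(\theta_{H_2})$ equals $(1-\eta)S_0$ for the encoding triple and $(1+\eta)S_0$ for the decoding triple. For small $\eta$, these two linear equations have a positive solution. As $\eta\to0$,
$$\frac{\alpha_2}{\alpha}\longrightarrow
\begin{cases}h(D*p)-h(D)&\text{(Wyner–Ziv)},\\ h(D)-h(p)&\text{(Gelfand–Pinsker)}.\end{cases}\tag{14}$$
Also $\alpha\ge\frac12$ and $\alpha_2+4/k<\frac32$, so there are at most $4k$ edges per symbol.

Since $t^2/2\le C(t)\le t^2\ln2$, both triples have $A\in[\frac12,2]$. The encoding triple has $S=\eta S_0>0$, so it satisfies (NC) by Lemma 12(b). Run the encoder with this triple multiplied by $1-\eta$. This preserves (NC) and makes $\bar\theta<1$, so Theorem 3 applies. The decoding triple has $S<0$, so Lemma 13 applies, and we take $\delta=\eta/k$ there.

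Choose, in order, $q$, then $w$, then $L\ge q/\eta$, then the number of decoder iterations, and finally the encoder's accuracy.

In both problems, the $H_1$ labels are uniform bits fixed as part of the code. The encoder forms a *header* containing:

- the spins $\hat\sigma_i$ outside $[q+1,L-q-1]$;
- the list of $H_1$-checks with $\hat\sigma_a\ne y_a$.

W.h.p. each item concerns an $O(\eta)$ fraction of the nodes. With run-length coding, the header has $O(\eta\log(1/\eta))N$ bits. It gives the decoder the boundary spins and every $H_1$-parity of $\hat\sigma$ exactly.

**(a)** Label the $G$-checks with the source. Send the header and all $H_2$-parities of $\hat\sigma$. By (14), the rate is as claimed when $\eta$ is small.

In the planted model, the side information at a $G$-check in $[q,L-q]$ observes $\sigma_a$ with reliability $(1-\eta)\theta(1-2p)$. So the decoder sees exactly the decoding triple. It recovers all but an $O(\eta/k)$ fraction of the spins, and hence all but an $O(\eta)$ fraction of the $G$-parities, as justified below. It outputs these parities, and the distortion is $D+O(\eta)$.

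To justify the parity bound, note that a variable reached through a Poisson check has one more check than a typical variable. Additional observations cannot increase the error of the optimal estimate on a tree. The bit error bound therefore holds at each of the check's $k$ variables, and a union bound applies.

**(b)** For every $\epsilon'>0$ there are binary codes of rate at least $1-\epsilon'$ that can be encoded, and decoded from some fixed positive fraction of errors, in linear time [20]. Fix such an outer code before choosing $\eta$.

Label the $G$-checks with the host sequence $s$. Label the $H_2$-checks with the outer codeword multiplied by a uniform dither that is part of the code. All labels are then independent and uniform.

Transmit $s_a\hat\sigma_a$ for each $G$-check $a$. This input has relative weight $D+O(\eta)$, and the receiver sees $\hat\sigma_a$ through a BSC($p$).

Send the header in $O(\eta\log(1/\eta))N$ further channel uses. In these, cancel the host and use a code from [20] with a constant number of repetitions. The effect on rate and weight vanishes as $\eta\to0$.

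The receiver again sees exactly the decoding triple. It runs BP, computes the $H_2$-parities of its estimate, and removes the dither. The result differs from the outer codeword only at checks violated by the encoder or containing a wrongly decoded spin. These form an $O(\eta)$ fraction. For small $\eta$, the outer decoder therefore recovers the message w.h.p. The rate follows from (14). ∎

## References

1. E. Martinian, M. J. Wainwright. Low-density constructions can achieve the Wyner-Ziv and Gelfand-Pinsker bounds. ISIT 2006; arXiv:cs/0605091.
2. M. J. Wainwright, E. Martinian. Low-density graph codes that are optimal for source/channel coding and binning. arXiv:0704.1818.
3. S. Kudekar, T. Richardson, R. Urbanke. Spatially coupled ensembles universally achieve capacity under belief propagation. *IEEE Trans. Inf. Theory*, 2013.
4. S. Kumar, A. J. Young, N. Macris, H. D. Pfister. Threshold saturation for spatially-coupled LDPC and LDGM codes on BMS channels. arXiv:1309.7543.
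5. K. Kasai. Spatially coupled MacKay–Neal codes achieve capacity on BMS channels at fixed degrees. arXiv:2609.15526.
6. E. Martinian, J. S. Yedidia. Iterative quantization using codes on graphs. Allerton, 2003.
7. S. H. Hassani, N. Macris, R. Urbanke. The space of solutions of coupled XORSAT formulae. arXiv:1303.0540.
8. V. Aref, N. Macris, R. Urbanke, M. Vuffray. Lossy source coding via spatially coupled LDGM ensembles. arXiv:1202.4959.
9. V. Aref, N. Macris, M. Vuffray. Approaching the rate-distortion limit with spatial coupling, belief propagation and decimation. *IEEE Trans. Inf. Theory*, 2015; arXiv:1307.5210.
10. S. Kumar, A. Vem, K. Narayanan, H. D. Pfister. Spatially-coupled codes for side-information problems. ISIT 2014.
11. C.-N. Chou, P. J. Love, J. S. Sandhu, J. Shi. Limitations of local quantum algorithms on random Max-k-XOR and beyond. arXiv:2108.06049.
12. S. B. Korada, R. Urbanke. Polar codes are optimal for lossy source coding. arXiv:0903.0307.
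13. A. El Alaoui, A. Montanari, M. Sellke. Sampling from the Sherrington–Kirkpatrick Gibbs measure via algorithmic stochastic localization. FOCS 2022.
14. D. Nam, A. Sly, L. Zhang. Ising model on trees and factors of IID. arXiv:2012.09484.
15. OpenAI. The sharp factor-of-IID threshold for the free Ising model on regular trees. Preprint, 2026, github.com/openai/math.
16. T. Richardson, R. Urbanke. *Modern Coding Theory*. Cambridge University Press, 2008.
17. M. Aizenman, C. M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.*, 1984.
18. G. Da Prato, P. Malliavin, D. Nualart. Compact families of Wiener functionals. *C. R. Acad. Sci. Paris*, 1992.
19. D. Guo, S. Shamai, S. Verdú. Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inf. Theory*, 2005.
20. V. Guruswami, P. Indyk. Linear-time encodable/decodable codes with near-optimal rate. *IEEE Trans. Inf. Theory*, 2005.
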